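\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\kk}{\mathfrak k}
\newcommand{\q}{\mathfrak q}
\newcommand{\n}{\mathfrak n}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\Nm}{\mathrm N}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\e}{\epsilon}

\begin{document}

\title{Quantum Chaos on $SL(2,\C)$ at the Planck Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Marshall conjectured that the microlocal lifts of Bianchi cusp forms of fixed weight and growing spectral parameter $r$ become equidistributed, and showed this to be equivalent to bounds for triple product $L$ functions. We prove the conjecture unconditionally, and uniformly for all bounded observables with Lipschitz constant $o(r)$. This range is optimal. In particular, mass is equidistributed in almost every ball whose radius is large compared with the wavelength. The proof combines the triple product formula, two amplification arguments and refined decoupling.
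\end{abstract}

\section{Introduction}

A Laplace eigenfunction with eigenvalue $r^2$ oscillates on the scale $1/r$, known as the Planck scale. On a negatively curved manifold, one expects its mass to be evenly distributed among balls which are large compared with this. For fixed balls this is part of the quantum unique ergodicity conjecture, or QUE, of Rudnick and Sarnak \cite{RS}. In the case of Hecke eigenfunctions it was proved on arithmetic surfaces by Lindenstrauss \cite{Li} and Soundararajan \cite{So}, and on arithmetic three manifolds by Shem-Tov and Silberman \cite{SS}, with escape of mass excluded by Zaman \cite{Za}. A logarithmic rate on the modular surface was recently found by Huang, Thorner and Zenz; see \cite{Hu, Ze}.

Marshall \cite{Ma} formulated QUE for automorphic representations $\pi$ of any fixed weight on a Bianchi manifold. Extending the work of Watson \cite{W}, he showed that his conjecture is equivalent to the bounds
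\begin{equation}
\label{ldecay}
\frac{L(1/2,\pi\otimes\pi\otimes\pi')}{L(1,\Ad\pi)^2}=o(r^2)
\end{equation}
for each fixed $\pi'$, together with their analogues for Hecke characters. In this paper we prove the conjecture, and show that the observable may be allowed to vary on any scale above the Planck scale.

Results near that scale have previously required either the Lindel\"of hypothesis or special forms. On the modular surface, Humphries \cite{H} deduced equidistribution in almost every ball of radius $r^{-1+\e}$ from the Lindel\"of hypothesis, and Humphries and Khan \cite{HK} proved it for dihedral forms. Chatzakos, Frot and Raulf \cite{CFR} treated shrinking balls on Bianchi manifolds under the same hypothesis. They also showed that equidistribution on arithmetic three manifolds can fail at special centres, so that one cannot ask for every ball.

Our approach is to show that $\pi$ cannot concentrate in phase space, and to turn this into equidistribution by averaging along the geodesic flow. The first step is to expand a product of two vectors of $\pi$ spectrally. By the triple product formula and subconvexity for $GL_2$, it has little mass on those forms whose Hecke eigenvalues fail to cancel. Amplification then rules out concentration at coarse scales, and extreme concentration on Gaussian beams. A second amplification, which uses odd tensor powers of the form, lets us reassemble the beams into wider pieces and reach the scale $r^{-1+\e}$. The remaining scales are handled by Euclidean harmonic analysis.

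The amplifier goes back to Iwaniec and Sarnak \cite{IS}, and its use against concentration to Bourgain and Lindenstrauss \cite{BL}. Playing nonconcentration against large deviations of time averages is in the spirit of Anantharaman \cite{An}. The last step uses the refined decoupling theorem of \cite{GIOW}, and is related to the high-low method of Guth, Maldague and Wang \cite{GMW}. We use no measure rigidity. Our error term saves only a power of $\log r$, and so we do not obtain a subconvex bound in (\ref{ldecay}).

We fix notation in section \ref{notation} and state our results in section \ref{results}. Section \ref{invariance} concerns the geodesic flow, and section \ref{tripleprod} the spectral expansion. The two amplification arguments occupy sections \ref{coarse} and \ref{caps}. We prove the main theorem in section \ref{descent}, and derive its consequences in section \ref{geometric}.

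\section{Notation}
\label{notation}

Let $F$ be an imaginary quadratic field of class number one, with integers $\OO$. Put $G=PGL(2,\C)$, $K=PU(2)$, $X=PGL(2,\OO)\backslash G$ and $Y=X/K$. Both $X$ and $Y$ carry their probability measures, and $g\Psi(x)=\Psi(xg)$. Let
\[
a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
H=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\quad a_t=\exp(tH).
\]
We give $\g=\p\oplus\kk$ its Cartan inner product, with $|H|=1$. This defines a left invariant metric on $G$, and Lipschitz constants on $X$. A sum over $Z$ runs over orthonormal bases of $\p$ and $\kk$, the first containing $H$, and $\Omega=\sum\pm Z^2$ is the Casimir operator, with the sign $+$ on $\p$. Let $G_t$ be the set of $g$ which move the origin of $\HH^3$ by at most $t$.

For $0<\rho\le1$, let $S_\rho$ be the average of the translations by $\exp(Z)\exp(Z')$, where $Z\in\p$ and $Z'\in\kk$ are uniformly distributed in the balls of radius $\rho$. Then $\Lip(S_\rho^*\Psi)\ll\|\Psi\|_\infty/\rho$ and $\|S^*_\rho\Psi-\Psi\|_\infty\ll\rho\Lip\Psi$.

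If $\chi(y)=(y/|y|)^{k/2}|y|^{ir}$ with $k$ even, let $I_\chi$ be the representation on functions satisfying $v(n(x)a(y)g)=\chi(y)|y|v(g)$. We call $k$ its weight and $r$ its spectral parameter. Restriction to $K$ realises it on a space $W_k\subset L^2(K)$ which is independent of $r$.

Throughout, $k$ is fixed, and $\pi$ is a cuspidal automorphic representation of $PGL_2$ over $F$, unramified at all finite places, with weight $k$ and large spectral parameter $r$. We write $v\mapsto\phi_v$ for its unitary embedding $W_k\to L^2(X)$, and put
\[
\Lambda=\log r,\qquad \mu_v(\Psi)=\int_X\Psi|\phi_v|^2.
\]
Implied constants may depend on $F$, $k$ and any fixed exponents. A quantity is \emph{negligible} if it is $O(r^{-C})$ for every $C$. We call $v$ \emph{tame} if $\|Z_1\cdots Z_jv\|\ll_j r^j$ for all $j\ge0$ and unit vectors $Z_i\in\g$. By the Sobolev inequality for cusp forms, $\|\phi_v\|_\infty$ and $\Lip\phi_v$ are then $O(r^C)$ for an absolute $C$.

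\subsection{Caps}

For $g\in K$ let $\omega=\omega(g)=\Ad(g^{-1})H$, which lies in the unit sphere $S^2\subset\p$. We say that $v$ is \emph{adapted to} $(\omega_0,\delta)$, or adapted at radius $\delta$, if its derivatives of order $j$ on $K$ are
\[
\ll_{j,C}\delta^{-j}(1+|\omega-\omega_0|/\delta)^{-C}
\]
for all $j,C\ge 0$. This implies $\|v\|\ll\delta$. Our estimates are uniform once the constants here are fixed, and we always take $\delta\ge r^{-1/2}$.

The Iwasawa decomposition gives
\begin{equation}
\label{action}
Zv=(1+ir)\langle Z,\omega\rangle v+\partial_Zv,
\end{equation}
where $\partial_Z$ is a vector field independent of $r$. If $Z$ is diagonal, the projection of $\partial_Z$ to $S^2$ vanishes at $\pm H$. Let $v$ be adapted to $(\omega_0,\delta)$, let $|Z|\le1$, and put $\nabla_Z=Z-ir\langle Z,\omega_0\rangle$. If $\vartheta$ is the angle between $\omega_0$ and $H$, it follows that
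\begin{equation}
\label{nabla}
(r\delta)^{-1}\nabla_Zv\text{ is adapted},\qquad
\|\nabla_Zv\|\ll r\delta^2(\delta+\sin\vartheta)\quad\text{for diagonal }Z.
\end{equation}
In particular $v/\delta$ is tame. Likewise, for $|Z|\ll L$ and $1\le L\le r^{1/2}$,
\begin{equation}
\label{euclid}
\exp(Z/r)v=e^{i\langle Z,\omega\rangle}v^Z,\qquad \|v^Z-v\|\ll L^2\|v\|_{C^1}/r.
\end{equation}
Here $v^Z$ is obtained from $v$ by a diffeomorphism which is $O(L/r)$ from the identity and a multiplier $e^{O(L^2/r)}$, with the same bounds for their derivatives on $K$ and in $Z/L$. Thus if $v$ is adapted, so are $v^Z$ and its derivatives in $Z/L$.

For $r^{-1/2}\le\delta\le1/2$ we fix a unit vector $\beta_\delta$, supported in $|\omega-H|\le\delta$, such that $\delta\beta_\delta$ is adapted to $(H,\delta)$.

\subsection{The Spectrum}

The spectrum of $L^2(X)$ consists of the constants, cuspidal representations, and Eisenstein series attached to unitary Hecke characters. If $\tau$ is of one of the last two kinds, with archimedean component $I_\chi$ and parameters $(k',r')$, put $|\tau|=2+|k'|+|r'|$. Then $\Omega$ acts on $\tau$ by $k'^2/4-r'^2-1$. The complex Casimir operator acts by $(k'/2+ir')^2-1$, so that $|\tau|^2\|u\|^2\ll\|u\|^2+\sum\|Zu\|^2$ for $u\in\tau$.

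For a prime $\q$ let $T_\q$ and $T_{\q^2}=T_\q^2-1$ be the unitarily normalised Hecke operators, which have nonnegative coefficients. Their eigenvalues are written $\lambda_\tau$, and $\lambda=\lambda_\pi$. By \cite{BB} we have $|\lambda_\tau(\q)|\le2\Nm\q^{7/64}$, and $|\chi(y)|=|y|^\theta$ with $|\theta|\le7/32$. As $F$ has no unramified quadratic character, $\Ad\tau$ is cuspidal for cuspidal $\tau$ and determines $\tau$ \cite{GJ, Ra}. We use the standard bounds
\begin{equation}
\label{standard}
L(1,\Ad\tau),\ |L(1,\chi^2)|\gg|\tau|^{-\e},\qquad
\sum_{\Nm\n\le x}\frac{\lambda(\n)^4+\lambda_{\Ad\pi}(\n)^2}{\Nm\n}\ll(xr)^\e,
\end{equation}
and the convexity bound; see \cite{HR, LiX}. The Hadamard factorisation of $L(s,\tau\otimes\tau)$ gives $-L'/L(1+u)\le1/u+O(\log|\tau|)$ for cuspidal $\tau$ and $0<u\le1$. Hence, for all $\tau$,
\begin{equation}
\label{mertens}
\sum_{\Nm\q\le x}\lambda_\tau(\q)^2\frac{\log\Nm\q}{\Nm\q}\ll\log(x|\tau|).
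\end{equation}

Our amplifiers are the following averages over the primes with $z<\Nm\q\le2z$:
\[
A_z=\operatorname{avg}(T_\q+T_{\q^2}),\qquad
B_z=\operatorname{avg}\big(\operatorname{sgn}(\lambda(\q))T_\q-1_{|\lambda(\q)|\le1}T_{\q^2}\big).
\]
We write $A_z(\tau)$ and $B_z(\tau)$ for their eigenvalues. Then $B_z(\pi)\ge1$, the coefficients of $B_z$ are majorised by those of $A_z$, and $A_z$ has norm $O(z)$ on every $L^p(X)$.

\section{Statement of Results}
\label{results}

\begin{theorem}
\label{main}
There is $c>0$ with the following property. Fix smooth vectors $v_1,v_2\in W_k$. For every $\pi$ as above and every Lipschitz function $\Psi$ on $X$ with $\|\Psi\|_\infty\le1$,
\[
\int_X\Psi\,\phi_{v_1}\overline{\phi_{v_2}}-\langle v_1,v_2\rangle\int_X\Psi
\ \ll_{v_1,v_2}\ \Big(\frac{\Lip\Psi}{r}\Big)^c+(\log r)^{-1/3}.
\]
\end{theorem}

No hypothesis is made on the Hecke eigenvalues, and $\Psi$ need not have compact support.

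\begin{cor}
\label{conj}
Conjecture 1 of \cite{Ma} is true. It holds uniformly for bounded symbols which have bounded $K$-types and Lipschitz constant $o(r)$.
\end{cor}

The condition $\Lip\Psi=o(r)$ for decay in theorem \ref{main} cannot be relaxed to $\Lip\Psi\le\e r$ for any fixed $\e>0$, as we show in section \ref{geometric}. For the next statement, fix a $K$-type of $W_k$ and let $s$ be the associated $L^2$ normalised automorphic section on $Y$. Thus $|s|^2$ is the average of $|\phi_v|^2$ over an orthonormal basis of that $K$-type. Hecke--Maass forms are the case of the trivial $K$-type.

\begin{cor}
\label{balls}
For $1/r\le\rho\le1$ we have
\[
\int_Y\Big|\frac1{\operatorname{vol}B(y,\rho)}\int_{B(y,\rho)}|s|^2\,d\mathrm{vol}-1\Big|\,dy\ll(\rho r)^{-c}+(\log r)^{-1/3},
\]
where the balls are taken in $\HH^3$. Moreover $\int_Y(|s|^2-M)_+\ll M^{-c}+(\log r)^{-1/3}$ for $M\ge1$, and $\|s\|_1\gg1$.
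\end{cor}

\section{Approximate $A$-invariance}
\label{invariance}

For a smooth unit vector $v$ put $\Psi^v=\int_K|v(g)|^2\,g\Psi\,dg$. This operation preserves the mean, and increases neither $\|\Psi\|_\infty$ nor $\Lip\Psi$. The following lemma is a quantitative form of the invariance of the microlocal lift in \cite{Zel, SV, Ma}.

\begin{lemma}
\label{flow}
There is an absolute integer $d\ge1$ such that, if $\|\Psi\|_\infty\le2$, $\Lip\Psi\le L$, $L\ge1$ and $t\ge0$, then
\[
\mu_v(\Psi)-\mu_{\beta_\delta}(a_t\Psi^v)\ll\|v\|_{C^d}^2(\delta+\delta^{-d}L/r)+\delta te^tL.
\]
\end{lemma}

\begin{proof}
Extend $v_1\otimes\overline{v_2}\mapsto\int\Psi\phi_{v_1}\overline{\phi_{v_2}}$ to smooth kernels $V$ on $K\times K$ with the same equivariance. The result satisfies $\mu_V(\Psi)\ll\|V\|_{C^{d_0}}\|\Psi\|_\infty$ for some absolute $d_0$, and $\mu_{ZV}(\Psi)=-\mu_V(Z\Psi)$. By (\ref{action}), $Z$ acts on kernels as $ir\langle Z,\omega_1-\omega_2\rangle$ plus a first order operator independent of $r$. If $V$ vanishes on the diagonal, Hadamard's lemma gives $V=\sum\langle Z,\omega_1-\omega_2\rangle V_Z$, and so
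\begin{equation}
\label{diag}
\mu_V(\Psi)\ll\|V\|_{C^{d_0+2}}L/r.
\end{equation}

Write $\beta=\beta_\delta$. The difference $\mu_v(\Psi)-\mu_\beta(\Psi^v)$ corresponds to a kernel whose value at $(h,h)$ is
\[
|v(h)|^2-\int_K|v(g)|^2|\beta(hg^{-1})|^2dg.
\]
This function has $C^{d_0+2}$ norm $O(\delta\|v\|^2_{C^{d_0+3}})$. We extend it to a kernel with the same bound, and apply (\ref{diag}) to what remains. This proves the case $t=0$.

If $\Psi'$ is real then so is $\langle\Omega\phi_\beta,\Psi'\phi_\beta\rangle$, and integration by parts gives
\[
\sum\pm\operatorname{Im}\langle Z\phi_\beta,(Z\Psi')\phi_\beta\rangle=0.
\]
By (\ref{nabla}) we have $Z\beta=ir\langle Z,H\rangle\beta+O(r\delta)$, so that $\mu_\beta(H\Psi')\ll\delta\Lip\Psi'$. We apply this to $a_u\Psi^v$, whose Lipschitz constant is at most $e^uL$, and integrate over $0\le u\le t$.
\end{proof}

Averaging along the flow also damps high frequencies.

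\begin{lemma}
\label{xray}
For $0<\rho\le t_0\le1$, the operator $\mathcal M\Psi=t_0^{-1}\int_0^{t_0}a_t\Psi^vdt$ satisfies
\[
\|\mathcal M(1-S_\rho^*)\|_{L^2\to L^2}\ll\|v\|_{C^1}^2(\rho/t_0)^{1/4}.
\]
\end{lemma}

\begin{proof}
The operator $\mathcal M^*\mathcal M$ is convolution with a function $\mathcal K$ on $G$. If $w$ is the Weyl element and $t>0$, the value $\mathcal K(g_1^{-1}a_tg_2)$ is a constant times
\[
\frac{(t_0-t)_+}{t_0^2\sinh^2t}\big(|v(g_1)v(g_2)|^2+|v(wg_1)v(wg_2)|^2\big).
\]
Thus $\mathcal K$ is $O(\|v\|_{C^1}^4/t_0t^2)$ and its gradient is $O(\|v\|_{C^1}^4/t_0t^3)$. If $h$ is within $2\rho$ of the identity, we treat $t\le4\rho$ and $t>4\rho$ separately and find that translation by $h$ changes $\mathcal K$ by $O(\|v\|_{C^1}^4(\rho/t_0)^{1/2})$ in $L^1$. Finally, $\|\mathcal M(1-h)\|^2\le2\|\mathcal M^*\mathcal M(1-h)\|$.
\end{proof}

\section{Triple Product Integrals}
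\label{tripleprod}

We consider two measures $\nu$ on the spectrum of $L^2(X)$.
\begin{enumerate}
\item[(a)] $v$ is tame, and $\nu$ is the integral over $h\in G_2$ of the spectral measures of $\phi_{hv}\overline{\phi_v}$. We put $\NN=1$ and $U=r$.
\item[(b)] $r^{-1/2}v$ is adapted at radius $r^{-1/2}$, and $\nu$ is the spectral measure of $|\phi_v|^2$. We put $\NN=r$ and $U=r^{1/2}$.
\end{enumerate}
This section is devoted to the following estimate.

\begin{prop}
\label{moment}
There are $\eta,\kappa_1>0$ such that, in both cases,
\[
\int A_z(\tau)^{2\ell}d\nu\ll\NN r^\e z^{-2\eta\ell}
\]
for all $z\ge\Lambda^{1/\eta}$ and integers $\ell\ge1$ with $z^\ell\le r^{\kappa_1}$.
\end{prop}

\subsection{The Total Mass}

Let $\psi(x)=e^{2\pi i(x+\bar x)}$ and $d^\times y=|y|^{-2}dy$. Let $W_v\in L^2(\C^\times,d^\times y)$ be the image of $v$ in the unitary Kirillov model. Up to an absolute constant, $|W_v(y)|/|y|$ is the modulus of the Fourier transform of $x\mapsto v(wn(x))$. If $\xi_0$ generates the inverse different, then
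\begin{equation}
\label{fourier}
\phi_v(n(x)a(y)g)=\varrho\sum_{0\ne\xi\in\OO}\frac{\lambda(\xi)}{|\xi|}W_{gv}(\xi_0\xi y)\psi(\xi_0\xi x),\qquad|\varrho|^2\asymp L(1,\Ad\pi)^{-1}.
\end{equation}
We integrate this over a Siegel set $|y|\gg1$, $g\in K$, with the measure $|y|^{-2}dx\,d^\times y\,dg$.

\begin{lemma}
\label{total}
The mass of $\nu$ is $O(\NN r^\e)$, and its mass on $|\tau|>Ur^\e$ is negligible.
\end{lemma}

\begin{proof}
Each derivative of $\phi_{hv}\overline{\phi_v}$ in case (a) costs $O(r)$. By (\ref{nabla}), each derivative of $|\phi_v|^2$ in case (b) costs $O(r^{1/2})$. This gives the second assertion.

In case (a), Parseval's formula and (\ref{standard}) show that the mass of $|\phi_v|^2$ above height $V$ is
\[
\ll r^\e\int_K\int|W_{gv}(y)|^2|y|^{-2}\sum_{|\xi_0\xi|\le|y|/V}\lambda(\xi)^2\,d^\times y\,dg\ll r^{3\e}V^{-2}.
\]
If $x$ has height $V$, the map $h\mapsto xh$ has multiplicity $O(V^2)$ on $G_2$. Therefore $\int_{G_2}|\phi_v(xh)|^2dh\ll r^{3\e}$ for every $x$, which suffices.

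In case (b), let $\vartheta$ be the angle between $H$ and the centre of the cap of $gv$. We apply (\ref{nabla}) repeatedly to the generators of $n(x)$. It shows that $W_{gv}$ may be truncated, with negligible error, to a disc of radius $r^{1/2+\e}$ whose centre has modulus $\asymp r\sin\vartheta$. The second part of (\ref{nabla}), and the inequality $\|u\|_4^4\ll\|u\|_2^2\|u\|_{H^1}^2$ on $\C^\times$ for $u=|y|^{-ir\cos\vartheta}W_{gv}$, give
\[
\int|W_{gv}|^4d^\times y\ll1+r\sin^2\vartheta.
\]
After truncation (\ref{fourier}) has $n\ll r^{1+2\e}$ terms. A trigonometric sum with $n$ coefficients $a_\xi$ has fourth moment at most $n^2\sum|a_\xi|^4$. Hence, by (\ref{standard}),
\[
\|\phi_v\|_4^4\ll 1+r^{2+O(\e)}\int_K\int_{|y|\gg1}|W_{gv}(y)|^4|y|^{-2}d^\times y\,dg,
\]
with $y$ restricted to the disc. The inner integral is $O(1/r)$ if $\sin\vartheta\ge r^{-1/2+2\e}$. The remaining $g$ have measure $O(r^{-1+4\e})$, and for them it is $O(r^{4\e})$.
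\end{proof}

\subsection{Archimedean Integrals}

For smooth $v_1,v_2$ and $g\in K$ define
\[
m_\chi(g)=\int W_{gv_1}(y)\overline{W_{gv_2}(y)}\chi(y)|y|^{-1}d^\times y,\qquad\chi^*=\overline\chi^{\,-1}.
\]
The identity of Michel and Venkatesh \cite[Lemma 3.4.2]{MV}, which is also the basis of the computations in \cite{Ma}, states that
\begin{equation}
\label{MVid}
\int_G\langle gv_1,v_1\rangle\overline{\langle gv_2,v_2\rangle}\langle I_\chi(g)u,u'\rangle_{L^2(K)}dg=c_0\int_Km_\chi u\cdot\overline{\int_Km_{\chi^*}u'}
\end{equation}
for unitary $\chi$, with $c_0>0$ absolute. Since $\pi_\infty$ is tempered, both sides continue holomorphically to $|\chi|=|\cdot|^\theta$ with $|\theta|<1$.

We combine this with Ichino's formula \cite{I}, and sum over dual bases of a cuspidal $\tau$. The spectral measure of $\phi_{v_1}\overline{\phi_{v_2}}$ then gives $\tau$ the mass
\begin{equation}
\label{ichino}
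\ll\LL(\tau)\|m_\chi\|_2\|m_{\chi^*}\|_2,\qquad
\LL(\tau)=\frac{|L(1/2,\tau)L(1/2,\Ad\pi\otimes\tau)|}{L(1,\Ad\pi)^2L(1,\Ad\tau)}.
\end{equation}
By Rankin--Selberg unfolding, its density on the continuous spectrum with respect to $dr'$ obeys the same bound, with
\[
\LL(\tau)=\frac{|L(1/2,\chi)L(1/2,\Ad\pi\otimes\chi)|^2}{L(1,\Ad\pi)^2|L(1,\chi^2)|^2}.
\]

\begin{lemma}
\label{local}
In case (a) take $(v_1,v_2)=(hv,v)$ and norms in $L^2(G_2\times K)$. In case (b) take $v_1=v_2=v$. Then for $|\theta|\le7/32$,
\[
\|m_\chi\|\,\|m_{\chi^*}\|\ll\NN U^{-2}r^{-2+3|\theta|/2+\e}.
\]
The constants have mass $O(\NN U^{-2})$ under $\nu$.
\end{lemma}

\begin{proof}
Let $f$ be smooth and supported in $G_t$. The function $r'\mapsto(k/2+ir')\langle I_{k,r'}(f)v_1,v_2\rangle$ is entire of exponential type at most $t$. The Plancherel density of $G$ is a constant times $k^2/4+r'^2$, so this function has $L^2(\R)$ norm $O(\|f\|_2\|v_1\|\|v_2\|)$. By the Paley--Wiener theorem its supremum is at most $t^{1/2}$ times that norm. By duality,
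\begin{equation}
\label{schur}
\int_{G_t}|\langle gv_1,v_2\rangle|^2dg\ll tr^{-2}\|v_1\|^2\|v_2\|^2.
\end{equation}
This gives the last assertion in case (a), and it is clear in case (b).

Let $J(u)=\int_K\int|W_{gv}|^2|y|^{-u}d^\times y\,dg$. We apply (\ref{MVid}) with $\chi=|\cdot|^{1-\e}$ and $u=u'=1$. The spherical function decays exponentially, so (\ref{schur}) gives $J(\e)J(2-\e)\ll r^{-2}\|v\|^4$. We also have $\|v\|^4\le J(\e)J(-\e)$, and $J(-\e)\ll r^\e$ because $v$ is tame. Thus $J(2-\e)\ll r^{-2+\e}$. If $P_g(V)=\int_{|y|\le V}|W_{gv}|^2d^\times y$, this shows that
\[
P(V):=\int_KP_g(V)dg\ll\min(1,V/r)^{2-\e}.
\]

Let $m^V$ be the part of $m_\chi$ with $V/2<|y|\le V$. In case (a), (\ref{schur}) gives $\|m^V\|\ll V^{\theta-1}P(V)^{1/2}r^{-1}$. Cauchy--Schwarz and the Iwasawa decomposition of $gh$ give the same bound with $P(CV)^{1/2}$ in place of $r^{-1}$.

In case (b), $\|m^V\|\ll V^{\theta-1}P(V)^{1/2}\sup_gP_g(V)^{1/2}$. We have $|gv(wn(x))|\ll r^{1/2}(1+|x|^2)^{-1}$, so the Hausdorff--Young inequality gives $P_g(V)\ll\min(1,rV^{2-\e})$. In both cases,
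\[
\|m^V\|\ll\NN^{1/2}U^{-1}V^{\theta-1}\min(1,V/r)^{1-\e/2}\min(1,r^{1/2}V^{1-\e/2}).
\]
Summing over dyadic $V$, we obtain $\|m_\chi\|\ll\NN^{1/2}U^{-1}r^{-1+2\e}\max(r^\theta,r^{-\theta/2})$.
\end{proof}

\subsection{Exceptional Representations}

The next lemma is Linnik's argument, in the form used by Duke and Kowalski \cite{DK}.

\begin{lemma}
\label{sieve}
For every $\e>0$ there is $\eta>0$ with the following property. Let $\Lambda^{1/\eta}\le z\le r$ and $B=\operatorname{avg}(c_\q T_\q+c'_\q T_{\q^2})$, where $|c_\q|,|c_\q'|\le1$ and the average is over $z<\Nm\q\le2z$. Among the $\tau$ with $|\tau|\le r^2$:
\begin{enumerate}
\item all but $O(r^\e)$ cuspidal ones satisfy $|B(\tau)|\le z^{-\eta}$;
\item all Eisenstein ones outside $O(r^\e)$ unit intervals satisfy $|B(\tau)-\operatorname{avg}c_\q'|\le z^{-\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ run over the cuspidal $\tau$, or over their adjoint lifts, or over a 1-separated set of characters with parameters $O(r^2)$. For some absolute $C$ and all $x\ge r^C$, the large sieve gives
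\[
\sum_\Pi\Big|\sum_{\Nm\n\le x}b_\n\lambda_\Pi(\n)\Big|^2\ll x^{1+\eta}\sum|b_\n|^2.
\]
This is classical for characters, and is contained in \cite{TZ} otherwise. An Eisenstein series has $\lambda_\tau(\q)=\chi(\q)+\overline\chi(\q)$ and $\lambda_\tau(\q^2)=1+\chi^2(\q)+\overline\chi^2(\q)$. It is therefore enough to count those $\Pi$ for which $S=\sum a_\q$ has $|S|\ge z^{1-2\eta}$, where $a_\q=c_\q\lambda_\Pi(\q)$.

Let $\ell$ be least with $z^\ell\ge r^C$, so that $\ell\le\Lambda\le z^\eta$. We have $\sum|a_\q|^2\ll z^{3/2}$, and hence $\prod(1+a_\q u)=e^{Su}(1+O(z^{6\eta-1/2}))$ on $|u|=\ell/|S|$. For small $\eta$, Cauchy's formula shows that the $\ell$-th elementary symmetric function of the $a_\q$ is $\gg|S|^\ell/\ell!$ in modulus. This is a sum to which the large sieve applies with $x=(2z)^\ell$. The number of $\Pi$ is thus $\ll z^{O(\eta\ell)}=r^{O(\eta)}$.
\end{proof}

\begin{proof}[Proof of proposition \ref{moment}]
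We may restrict to $|\tau|\le Ur^\e$. The subconvexity theorem \cite[Theorem 1.1]{MV} gives $0<c_1<1$ such that $L(1/2,\tau)$ and $L(1/2,\chi)^2$ are $O(U^{1-c_1}r^\e)$. The convexity bound gives $L(1/2,\Ad\pi\otimes\tau)\ll Ur^{2+O(\e)}$.

The approximate functional equation for $L(1/2,\Ad\pi\otimes\chi)$ has length $Ur^{2+O(\e)}$. The mean value theorem for Hecke characters states that
\[
\sum_{|k'|\le U}\int_{-U}^U\Big|\sum_{\Nm\n\le x}b_\n\chi(\n)\Big|^2dr'\ll(U^2+x)\sum|b_\n|^2.
\]
With (\ref{standard}), it bounds the second moment of $L(1/2,\Ad\pi\otimes\chi)$ over our range by $Ur^{2+O(\e)}$.

By (\ref{ichino}) and lemma \ref{local}, each tempered cuspidal $\tau$, and also the whole continuous spectrum, has mass $O(\NN U^{-c_1}r^{O(\e)})$. There are finitely many $\tau$ with $\theta\ne0$. They have $\LL(\tau)\ll r^{2+\e}$, and so mass $O(\NN U^{-2}r^{1/3})$.

We apply lemma \ref{sieve} to $A_z$ with exponent $c_1/10$, taking $\eta<1/2$. We find that $|A_z(\tau)|\le z^{-\eta}$ outside a set of mass $O(\NN r^{-c_1/3})$. On that set $A_z(\tau)^{2\ell}\le z^{3\ell}$. The proposition follows from lemma \ref{total}, with $\kappa_1=c_1/12$.
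\end{proof}

\section{Amplification at Coarse Scales}
\label{coarse}

In this section $\kappa>0$ is a sufficiently small constant, with $\kappa<1/(10d)$.

\begin{prop}
\label{Lalpha}
There are $\alpha>1$ and $C$ such that $\int_X(S_\rho|\phi_v|^2)^\alpha\ll\Lambda^C$ for all tame unit vectors $v$ and $r^{-\kappa}\le\rho\le1$.
\end{prop}

\begin{proof}
Let $\vec\phi(x)$ be the function $h\mapsto\phi_v(xh)$, viewed in $L^2$ of the probability measure which defines $S_\rho$. Put
\[
f=|\vec\phi|^2=S_\rho|\phi_v|^2,\qquad\Phi=\vec\phi\otimes\overline{\vec\phi},\qquad\sigma=f^{\alpha/2-1}\Phi,\qquad I=\int f^\alpha=\|\sigma\|_2^2\ge1.
\]
Take $z=\Lambda^{8/\eta}$ and $A=A_z$, and define $\alpha$ by $2-2/\alpha=\eta/4$. Since $B_z(\pi)\ge1$, we have $I\le\langle B_z\vec\phi,f^{\alpha-1}\vec\phi\rangle$. For any two points $x,x'$,
\[
\big|\langle\vec\phi(x'),f(x)^{\alpha-1}\vec\phi(x)\rangle\big|^2=\langle\sigma(x'),\sigma(x)\rangle\, f(x')^{1-\alpha/2}f(x)^{3\alpha/2-1}.
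\]
Cauchy--Schwarz therefore gives
\begin{equation}
\label{twofactors}
I^2\le\langle A\sigma,\sigma\rangle\,\langle Af^{1-\alpha/2},f^{3\alpha/2-1}\rangle.
\end{equation}

Let $\sigma_1$ be the part of $\sigma$ on which $f\ge z^{-4}$, so that $\|A(\sigma-\sigma_1)\|\ll1/z$. The kernel $\langle\Phi(x'),\Phi(x)\rangle$ is nonnegative, and so $\|A^\ell\sigma_1\|\le z^2\|A^\ell\Phi\|$. Let $\ell$ be maximal with $z^\ell\le r^{\kappa_1}$. Case (a) of proposition \ref{moment} gives
\[
\|A^\ell\sigma_1\|\ll z^2\rho^{-3}r^\e z^{-\eta\ell}\le z^{-\eta\ell/2}
\]
if $\kappa\le\eta\kappa_1/20$. As $A$ is self-adjoint, $\|A\sigma_1\|\le\|\sigma_1\|^{1-1/\ell}\|A^\ell\sigma_1\|^{1/\ell}$. Thus $\langle A\sigma,\sigma\rangle\ll z^{-\eta/2}I$.

For the second factor put $p=2\alpha/(2-\alpha)$. Then $\|f^{1-\alpha/2}\|_p=I^{1/p}$ and $\|f^{3\alpha/2-1}\|_{p'}=I^{1/p'}$. Let $S$ be convolution with a smooth probability bump of radius $r^{-C}$. For large $C$ it changes $f^{1-\alpha/2}$ by $O(1/r)$ pointwise, and its norm on $\tau$ is $O(\min(1,r^{2C}|\tau|^{-2}))$. By (\ref{mertens}), the operator $u\mapsto AS(u-\int u)$ has norm $O(\Lambda)$ on $L^2$. Its norm on $L^\infty$ is $O(z)$, so by interpolation its norm on $L^p$ is $O(\Lambda z^{1-2/p})=O(z^{3\eta/8})$. The mean of $f^{1-\alpha/2}$ is at most 1, and (\ref{twofactors}) becomes
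\[
I^{1/p}\ll z^{-\eta/2}(z+z^{3\eta/8}I^{1/p}).
\]
Hence $I\ll z^p$.
\end{proof}

\begin{prop}
\label{beam}
If $v$ is adapted at radius $r^{-1/2}$, then $\|(|\phi_v|-r^{-\kappa})_+\|_2\ll r^{-1/2-\kappa}$.
\end{prop}

\begin{proof}
Put $\phi=r^{1/2}\phi_v$, $\kappa_2=\eta\kappa_1/3$ and $M=r^{1/2-\kappa_2}$. Let $z=r^{\kappa_1/\ell}$, where $\ell$ is a fixed integer so large that $z\le r^{\kappa_2/4}$. The function $h=|\phi|1_{|\phi|\ge M}$ is at most $|\phi|^2/M$. Case (b) of proposition \ref{moment} gives $\|A_z^\ell h\|\ll r^{\kappa_2+\e}z^{-\eta\ell}$, and so $\|A_zh\|\ll z^{-\eta/2}$. The proposition follows from $|\phi|\le A_z|\phi|\le A_zh+O(zM)$.
\end{proof}

We may now prove equidistribution down to the scale $\rho_*=r^{-\kappa/3}$.

\begin{prop}
\label{coarseQUE}
If $v$ is a unit vector with $\|v\|_{C^d}\le\Lambda^{C}$ for a fixed $C$, then $\|S_{\rho_*}|\phi_v|^2-1\|_1\ll\Lambda^{-2/5}$.
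\end{prop}

\begin{proof}
By duality we must estimate $\mu_v(\Psi)-\int\Psi$ for real $\Psi$ with $|\Psi|\le1$ and $\Lip\Psi\ll r^{\kappa/3}$. Put $\delta=r^{-\kappa}$ and $f=S_\delta|\phi_{\beta_\delta}|^2$. For such functions, and their differences, lemma \ref{flow} gives
\begin{equation}
\label{timeavg}
\mu_v(\Psi)=\int f\cdot a_t\Psi^v+O(r^{-\kappa/4}),\qquad0\le t\le\kappa\Lambda/3.
\end{equation}
Write $\Psi=\Psi_1+\Psi_2$, where $\Psi_1=S_\rho^*\Psi$ and $\rho=\Lambda^{-C'}$. By lemma \ref{xray} with $t_0=1$, the bounded function $\mathcal M\Psi_2$ has $L^{\alpha'}$ norm less than any given negative power of $\Lambda$, once $C'$ is large. Proposition \ref{Lalpha} and (\ref{timeavg}) then give $\mu_v(\Psi_2)\ll1/\Lambda$.

Since $\|f\|_1=1$, interpolation with proposition \ref{Lalpha} gives a fixed even integer $q$ with $\|f\|_{q'}\ll\Lambda^{1/20}$. With an error $O(1/\Lambda)$ in $L^q$, we replace $\Psi_1^v$ by a bounded smooth function $\Psi_0$, supported at height $\Lambda^{O(1)}$, whose derivatives of each order are $\Lambda^{O(1)}$. Let $\overline\Psi$ be the average of $a_t\Psi_0-\int\Psi_0$ over $n\asymp\Lambda^{19/20}$ times in $[0,\kappa\Lambda/3]$ spaced by $\Lambda^{1/20}$.

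We use exponential mixing of all orders \cite[Theorem 1.1]{BEG}. It states that the integral of a product of boundedly many translates equals the product of their integrals, up to Sobolev norms times a factor which decays exponentially in their separation. In the expansion of $\int\overline\Psi^{\,q}$, every term in which some time occurs exactly once is therefore $O(\Lambda^{-q})$. Thus $\|\overline\Psi\|_q\ll n^{-1/2}$, and $\int f\overline\Psi\ll\Lambda^{1/20-19/40}$.
\end{proof}

\section{Nonconcentration of Caps}
\label{caps}

We measure the concentration of a cap by
\[
\mathcal E(\delta)=\int_X\big(|\phi_{\beta_\delta}|^2-\delta^{-1/50}\big)_+.
\]

\begin{prop}
\label{capbound}
For each fixed $0<a\le\kappa$ we have $\mathcal E(r^{-a})\ll\Lambda^{-1/2}$.
\end{prop}

Proposition \ref{beam} says that a single beam is rarely large. We first show that many beams rarely pass through a small set, and then combine the two facts by induction on the radius.

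\subsection{Odd Tensor Powers}

\begin{lemma}
\label{odd}
Fix $0<\e<1$. Let $r^{-1/2}\le\delta\le\Delta\le1/100$, and put $\delta_1^2=r^\e\Delta\delta$. Let $\{v_l\}$ be a finite family such that $v_l/c_l$ is adapted to $(\omega_l,\delta)$, where $|\omega_l-H|\le\Delta$ and $\sum c_l^2\delta^2\ll1$. Suppose that $\psi_l$ and $\tilde h\ge0$ are measurable functions on $X$ with
\[
\|\tilde h\|_2\ll1,\quad\|\tilde h\|_1\ll r^{-\e},\quad\sum_l|\psi_l|^2\le\tilde h^2,\quad\sum_{|\omega_l-\omega|\le\delta_1}|\psi_l|^2\ll r^{-\e}\tilde h^2\ \text{ for all }\omega.
\]
Then $\sum_l\langle\phi_{v_l},\psi_l\rangle\ll\Lambda^{-1/2}$.
\end{lemma}

\begin{proof}
\emph{The amplifier.} Let $A$ and $B$ be the averages of $A_z$ and $B_z$ over the powers of two $z\in[r^{\e/10},r^{\e/5}]$. Let $b\in[0,1]$ be the corresponding average of $1_{|\lambda(\q)|\le1}$, and put $B'=B(B+b)$. Then $B'(\pi)\ge1$, and $B'$ is majorised by $A'=A^2+A$.

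The second factor in $B'$ makes it small on the continuous spectrum. Indeed, we apply lemma \ref{sieve} with exponent $\e/100$ to each $z$. It gives $c_2>0$ such that $B'(\tau)\ll r^{-c_2}$ for $|\tau|\le r^{1+\e/2}$, unless the eigenvalue of $\Omega$ lies in a set $\mathcal B$ which is a union of $O(r^{\e/50})$ intervals of length $r^{1+\e}\le r^2\delta_1^2$.

By (\ref{mertens}), $A'(\tau)$ and $B'(\tau)$ are $O((1+\Lambda^{-1}\log|\tau|)^2)$. Hence
\begin{equation}
\label{bounded}
\|A'u\|+\|B'u\|\ll1\quad\text{if}\quad\textstyle\int u=0,\ \|u\|\ll1,\ \sum\|Zu\|\ll r^2.
\end{equation}
On the constants both operators are $O(r^{2\e/5})$. Put $\vec\phi=(\phi_{v_l})$, $\vec\psi=(\psi_l)$ and $h=|\vec\phi|$. Since $\|\tilde h\|_1\ll r^{-\e}$, we conclude that $\langle A'h,\tilde h\rangle\ll1$.

\emph{Reduction to tensor powers.} For $j\ge1$ define
\[
\sigma=h^{-2j}\,\vec\phi^{\,\otimes(j+1)}\otimes\overline{\vec\phi}^{\,\otimes j},\qquad
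\tilde\sigma=\tilde h^{-2j}\,\vec\psi^{\,\otimes(j+1)}\otimes\overline{\vec\psi}^{\,\otimes j}.
\]
If $\langle\vec\phi(x'),\vec\psi(x)\rangle=h(x')\tilde h(x)\zeta$, then $|\zeta|\le1$ and $\langle\sigma(x'),\tilde\sigma(x)\rangle=h(x')\tilde h(x)\zeta|\zeta|^{2j}$. As $|\zeta|(1-|\zeta|^2)^D\le D^{-1/2}$, we have
\[
\zeta=\sum_{j=1}^D(-1)^{j+1}\binom Dj\zeta|\zeta|^{2j}+O(D^{-1/2}).
\]
It follows that
\[
|\langle\vec\phi,\vec\psi\rangle|\le|\langle B'\vec\phi,\vec\psi\rangle|\le2^D\max_{1\le j\le D}|\langle B'\sigma,\tilde\sigma\rangle|+D^{-1/2}\langle A'h,\tilde h\rangle.
\]
We shall show that $\langle B'\sigma,\tilde\sigma\rangle\ll r^{-c_3}$ for some $c_3>0$ and all $1\le j\le\Lambda$. The lemma then follows on taking $D$ to be a small multiple of $\Lambda$. The projection of $\sigma$ to the constants contributes $O(r^{-3\e/5})$, and we disregard it.

Index the components by $\mathbf l=(l_1,\ldots,l_{2j+1})$, and put $\xi_{\mathbf l}=r\sum\pm\omega_{l_i}$, with minus signs on the conjugated factors. Call $\mathbf l$ resonant if $-|\xi_{\mathbf l}|^2$ is within $r^2\delta_1^2$ of $\mathcal B$.

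\emph{Nonresonant components.} Let $\nabla_Z$ act on $\phi_{v_l}$ by $Z-ir\langle Z,\omega_l\rangle$, and on $\sigma_{\mathbf l}$ by $Z-i\langle Z,\xi_{\mathbf l}\rangle$. We have $|Zh|\le|\nabla_Z\vec\phi|$, and so $|\nabla_Z\sigma|\le(4j+1)|\nabla_Z\vec\phi|$. By (\ref{nabla}),
\[
\|\nabla_Z\sigma\|\ll\Lambda r\delta,\qquad\|\nabla_H\sigma\|\ll\Lambda r\Delta\delta.
\]
On the component $\mathbf l$ there is the identity $\Omega+|\xi_{\mathbf l}|^2=\sum\pm\nabla_Z^2+2i\nabla_{\xi_{\mathbf l}}$. The sign of $\Omega+|\xi_{\mathbf l}|^2$ is a contraction which commutes with $G$. Inserting it and integrating by parts, we obtain
\[
\big\langle\,|\Omega+|\xi_{\mathbf l}|^2|\,u,u\big\rangle\le\sum\|\nabla_Zu\|^2+2\|\nabla_{\xi_{\mathbf l}}u\|\|u\|
\]
for smooth $u$, and by approximation for $u=\sigma_{\mathbf l}$. Since $\xi_{\mathbf l}=rH+O(\Lambda r\Delta)$, the sum of the right side over $\mathbf l$ is $O(\Lambda^2r^2\Delta\delta)$. The nonresonant components therefore have total spectral mass $O(\Lambda^2r^{-\e})$ on $\mathcal B$. Also $\|Z\sigma\|\ll\Lambda r$, so the range $|\tau|>r^{1+\e/2}$ contributes $O(\Lambda^2r^{-\e})$ to $\|B'\sigma\|^2$. The nonresonant part of $B'\sigma$ thus has norm $O(r^{-c_2}+\Lambda r^{-\e/2})$.

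\emph{Resonant components.} By (\ref{bounded}) it suffices to show that the resonant part of $\tilde\sigma$ is small. Fix $x$, and let $m$ be the measure of mass at most one which assigns $|\psi_l|^2/\tilde h^2$ to $\omega_l$. Then $|\tilde\sigma_{\mathbf l}|^2/\tilde h^2$ is the product measure of $\mathbf l$.

Fix all but three of the variables, and let $P$ be the $m^3$ measure of the triples for which $|\sum\pm\omega_i|^2$ lies in a given interval of length $3\delta_1^2$. By three applications of Cauchy--Schwarz, $P^8$ is at most the measure of those $(\omega_i,\omega_i')_{i\le3}$ for which all eight triples have this property. On taking second differences, we see that the vectors $\omega_i-\omega_i'$ then have pairwise inner products $O(\delta_1^2)$. These three vectors lie within an angle $1/10$ of the plane $H^\perp$, so two of them make an angle whose cosine is at least $1/4$ in modulus. One of them therefore has length $O(\delta_1)$, and our hypothesis gives $P^8\ll r^{-\e}$.

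Summing over the intervals of $\mathcal B$, we find that the resonant part of $\tilde\sigma$ has squared norm $O(r^{\e/50-\e/8})$.
\end{proof}

\subsection{Proof of Proposition \ref{capbound}}

Put $\e=a/2000$, $N=r^\e$, $Q=r^{\e^2}$ and $\delta_j=r^{-a}N^{-j}$. Let $J\le1/(2\e)$ be least with $\delta_J<N^4r^{-1/2}$, and define
\[
b_J=N^9r^{-\kappa},\qquad b_j=N^7\delta_j+Q^2b_{j+1}.
\]
We shall prove by descending induction that
\begin{equation}
\label{claim}
\|(|\phi_v|-b_j)_+\|_2\ll\delta_j\Lambda^{-1/4}\quad\text{whenever $v$ is adapted at radius }\delta_j.
\end{equation}
As $Q^{2J}\le N$ we have $b_0\ll N^{10}\delta_0$, and $N^{20}=\delta_0^{-1/100}$. The case $j=0$ therefore implies the proposition. When $j=J$, a partition of unity writes $v$ as a combination of vectors adapted at radius $r^{-1/2}$, with coefficients of total size $O(N^8)$. Then (\ref{claim}) follows from proposition \ref{beam}.

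Now let $j<J$ and $\delta=\delta_j$. After a rotation and a negligible change, we may assume that $v$ is adapted to $(H,\delta)$ and supported in $|\omega-H|\le N\delta/4$.

\emph{A decomposition into smaller caps.} Identify $\C=\R^2$ with $H^\perp\subset\p$ by sending $y$ to the $\p$ component of $\log n(y)$. Fix a real $w\in C_0^\infty((-\pi,\pi)^2)$ with $\int w^2=1$. For $l\in L^{-1}\Z^2$ define
\[
P_l^Lu=\frac1{2\pi}\int w(y)e^{-iL\langle y,l\rangle}\,n(Ly/r)u\,dy.
\]
For functions on $X$, Parseval's formula gives
\begin{equation}
\label{parseval}
\sum_l|P_l^Lu(x)|^2=\int w(y)^2|u(xn(Ly/r))|^2dy.
\end{equation}
Consequently $\sum(P_l^L)^*P_l^L=1$. The map $(u_l)\mapsto\sum(P^L_l)^*u_l$ has norm at most one from $L^2(\ell^2)$ to $L^2$, and visibly also from $L^\infty(\ell^1)$ to $L^\infty$.

Let $\omega_l$ be the point near $H$ which projects to $l$. Suppose that $u$ is adapted to $(\omega_0,\delta')$ and supported in $|\omega-H|\le N\delta/2$, and that $1/\delta\le 1/\delta'\le L\le r^{1/2}$. We insert (\ref{euclid}) and integrate by parts in $y$. This shows that for $|l|\le N\delta$ and any $C$,
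\begin{equation}
\label{pieces}
(1+|\omega_l-\omega_0|/\delta')^CP_l^Lu\quad\text{is adapted to }(\omega_l,1/L),
\end{equation}
and that the remaining $l$ are negligible in total. We omit them from now on.

Take $L_1=N/\delta$ and $L_2=N^4/\delta$. Put $\phi_i=P_i^{L_1}\phi_v$ and $h=(\sum|\phi_i|^2)^{1/2}$, so that $\|h\|_2\ll\delta$ and there are $O(N^4)$ indices $i$. Let $E=\{h\ge N^4\delta\}$ and
\[
\psi_i=\phi_i\,1_E\,1_{|\phi_i|\le h/Q}.
\]

\emph{The functions $\psi_i$ are small.} Put $\phi_{il}=P_l^{L_2}\phi_i$ and $\psi_{il}=P_l^{L_2}\psi_i$. Up to a negligible error,
\[
\sum_i\|\psi_i\|^2=\sum_i\langle\phi_i,\psi_i\rangle=\sum_{|l-i|\le Q^{1/2}/L_1}\langle\phi_{il},\psi_{il}\rangle,
\]
where the other pairs have been discarded using (\ref{pieces}). Define
\[
\tilde h(x)^2=\int w(y)^2(h^21_E)(xn(L_2y/r))\,dy.
\]
Then $\|\tilde h\|_2\ll\delta$. By (\ref{parseval}), $\sum_{i,l}|\psi_{il}|^2\le\tilde h^2$, and $\sum_l|\psi_{il}|^2\le\tilde h^2/Q^2$ for each $i$. The pairs with $\omega_l$ in a given cap of radius $\delta/N$ involve $O(Q)$ values of $i$, and so contribute $O(\tilde h^2/Q)$.

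If $\tilde h(x)\ne0$, then (\ref{parseval}) for $L_1$ gives
\[
\int_{|y|\le10}|\phi_v(xn(L_2y/r))|^2dy\gg N^{-6}(N^4\delta)^2.
\]
The support of $\tilde h$ thus has measure $O(N^{-2})$, and $\|\tilde h\|_1\ll\delta/N$. After dividing all functions by $\delta$, we may apply lemma \ref{odd} with exponent $\e^2$, caps of radius $\delta/N^4$, and $\Delta=2N\delta$. Its condition on the vectors follows from two applications of (\ref{pieces}), and its radius $\delta_1$ is at most $\delta/N$. We obtain $\sum\|\psi_i\|^2\ll\delta^2\Lambda^{-1/2}$.

\emph{Conclusion.} Outside $E$ we have $\sum|\phi_i|\ll N^2h\le N^6\delta$. At a point of $E$, at most $Q^2$ of the $\phi_i-\psi_i$ are nonzero, and we truncate these at modulus $b_{j+1}$. By (\ref{pieces}) and the inductive hypothesis, the squared $L^2(\ell^2)$ error in doing so is $O(N^2\delta_{j+1}^2\Lambda^{-1/2})=O(\delta^2\Lambda^{-1/2})$.

Thus $(\phi_i)$ is within $O(\delta\Lambda^{-1/4})$ of a family with $L^\infty(\ell^1)$ norm at most $b_j$. Applying $\sum(P_i^{L_1})^*$ proves (\ref{claim}). \qed

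\section{Descent to the Planck Scale}
\label{descent}

We need two lemmas which pass in opposite directions between caps and mass. The first says that if caps do not concentrate, then mass does not fluctuate.

\begin{lemma}
\label{band}
Let $v$ be a unit vector with $\|v\|_{C^d}\le\delta^{-1/50}$. If $\delta^{-2d}/r\le\rho\le\delta$ and $\rho\le\rho'\le\rho\delta^{-1/3}$, then
\[
\|(S_\rho-S_{\rho'})|\phi_v|^2\|_1\ll\mathcal E(\delta)+\delta^{1/50}.
\]
\end{lemma}

\begin{proof}
We must bound $\mu_v(\Psi)$, where $\Psi=(S_\rho-S_{\rho'})^*\Psi_0$ and $|\Psi_0|\le1$. Take $t_0=\rho\delta^{-2/3}$. Lemma \ref{flow} gives $\mu_v(\Psi)=\mu_{\beta_\delta}(\mathcal M\Psi)+O(\delta^{1/3})$. Moreover
\[
|\mu_{\beta_\delta}(\mathcal M\Psi)|\le2\mathcal E(\delta)+\delta^{-1/50}\|\mathcal M\Psi\|_2,
\]
and $\|\mathcal M\Psi\|_2\ll\delta^{1/12-1/25}$ by lemma \ref{xray}.
\end{proof}

The second says that a bound for the mass on balls of $R$ wavelengths gives a pointwise bound, outside a set of small mass. It rests on the following Euclidean estimate. Let $f\in L^2(\R^3)$ have Fourier support within $R^{-2}$ of $S^2$. Let $E$ lie in a ball of radius $R^2$, and have density at most $\gamma\ge1/R$ in each cube of a grid of side $R/2$. Then
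\begin{equation}
\label{weighted}
\int_E|f|^2\ll_\e R^\e\gamma^{1/2}\|f\|_2^2.
\end{equation}

Estimates of this kind are due to Carbery, Iliopoulou and Wang \cite{CIW}, and we recall the deduction from refined decoupling. Decompose $f$ into wave packets $f_T$ on tubes of radius $R^{1+\e}$ and length $R^2$. After dyadic pigeonholing, we may assume that there are $n$ packets with comparable $L^2$ norms and comparable $L^4$ norms. We may also restrict to a union $V$ of cubes which each meet about $m$ tubes, so that $|V|\ll R^{4+O(\e)}n/m$. Then \cite[Theorem 4.2]{GIOW} states that
\[
\int_V\Big|\sum f_T\Big|^4\ll R^{O(\e)}m\sum\|f_T\|_4^4.
\]
Bernstein's inequality gives $\|f_T\|_4^4\ll R^{-4}\|f_T\|_2^4$. Since $|E\cap V|\le\gamma|V|$, (\ref{weighted}) follows by Cauchy--Schwarz.

\begin{lemma}
\label{decouple}
Let $v$ be a unit vector with $\|v\|_{C^1}\le R\le r^{1/12}$, and let $0<M_0\le M\le RM_0$. Then
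\[
\int(|\phi_v|^2-M)_+\le C\int(S_{R/r}|\phi_v|^2-M_0)_++O_\e\big(R^\e(M_0/M)^{1/2}+r^{-1/2}\big),
\]
where $C$ is absolute.
\end{lemma}

\begin{proof}
For $x\in X$ and $y\in\p$, let $f_x(y)$ be the value at $x$ of the form attached to the vector $e^{i\langle y,\omega\rangle}v$. Then $f_x$ is the Fourier transform of a distribution on $S^2$, and $\int_X|f_x(y)|^2dx=1$ for every $y$. Let $D$ be a cube of side $\asymp R^2$ which is a union of grid cubes and lies in the ball of radius $R^2$ about $0$. Choose a Schwartz function $w$ with Fourier support in the ball of radius $R^{-2}$, such that $|w|\ge1$ on $D$ and $\|w\|_2^2\ll|D|$.

Let $F_x(y)$ be the mean of $|f_x|^2$ over $B(y,R)$. On a grid cube where the mean of $|f_x|^2$ exceeds $70M_0$, we have $\int|f_x|^2\ll\int(F_x-M_0)_+$. On the other cubes the set $|f_x|^2>M$ has density $O(M_0/M)$, and we apply (\ref{weighted}) to $wf_x$. Therefore
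\[
\int_D(|f_x|^2-M)_+\le C\int_D(F_x-M_0)_++O_\e\big(R^\e(M_0/M)^{1/2}\|wf_x\|_2^2\big).
\]
Fix $y\in D$. By (\ref{euclid}), the functions $x\mapsto|f_x(y)|^2$ and $x\mapsto F_x(y)$ are within $O(R^6/r)$ in $L^1(X)$ of the translates of $|\phi_v|^2$ and $S_{R/r}|\phi_v|^2$ by $\exp(y/r)$. Integrating over $x$ and dividing by $|D|$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix $a=\min(\kappa/3,1/(24d))$ and $b=1+1/(6d)$. We now put
\[
\delta_j=r^{-ab^{-j}},\qquad\rho_j=\delta_j^{-2d}/r,\qquad \mathcal E_j=\mathcal E(\delta_j)
\]
for those $j\ge0$ with $\delta_j\le1/2$. Thus $b^j\ll\Lambda$ and $\rho_{j-1}=\rho_j\delta_j^{-1/3}$. We apply lemma \ref{band} with $\delta_i$ to pass from $\rho_i$ to $\rho_{i-1}$, and a bounded number of times with $\delta_0$ to pass from $\rho_0$ to $\rho_*$. For a unit vector with $\|v\|_{C^d}\le\delta_j^{-1/50}$, this gives
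\begin{equation}
\label{telescope}
\|(S_{\rho_j}-S_{\rho_*})|\phi_v|^2\|_1\ll\sum_{i\le j}\mathcal E_i+\delta_j^{1/50}.
\end{equation}

Let $c_4=\min(1/400,(\alpha-1)/200)$. We have
\begin{equation}
\label{top}
\int\big(S_{\rho_*}|\phi_{\beta_\delta}|^2-\delta^{-1/100}\big)_+\ll\delta^{c_4}+\Lambda^{-2/5}.
\end{equation}
Indeed, proposition \ref{Lalpha} bounds the left side by $\Lambda^C\delta^{(\alpha-1)/100}$. This suffices unless $1/\delta$ is at most a fixed power of $\Lambda$, and in that case proposition \ref{coarseQUE} applies.

Let $J$ be a large fixed integer, and put $\delta=\delta_{j+J}$ and $v=\beta_\delta$. Then $\|v\|_{C^d}\le\delta_j^{-1/50}$. We apply lemma \ref{decouple} with $R=r\rho_j$, $M=\delta^{-1/50}$ and $M_0=\delta^{-1/100}$, choosing $\e$ in terms of $J$ so that $R^\e\le\delta^{-1/400}$. By (\ref{telescope}) and (\ref{top}),
\begin{equation}
\label{recursion}
\mathcal E_{j+J}\le C\sum_{i\le j}\mathcal E_i+O_J\big(\delta_{j+J}^{c_4}+\Lambda^{-2/5}\big),
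\end{equation}
where $C$ is independent of $J$.

Put $u_j=\delta_j^{c_4}+b^{j/20}\Lambda^{-2/5}$. Then $\sum_{i\le j}u_i\ll u_j$, and $u_j/u_{j+J}$ tends to zero uniformly as $J\to\infty$. We fix $J$ so that $C\sum_{i\le j}u_i\le u_{j+J}/2$. Proposition \ref{capbound} gives $\mathcal E_j\ll u_j$ for $j<J$, and induction using (\ref{recursion}) extends this to all $j$ with a uniform constant. Since $b^j\ll\Lambda$, (\ref{telescope}) and proposition \ref{coarseQUE} now give
\begin{equation}
\label{final}
\|S_{\rho_j}|\phi_v|^2-1\|_1\ll\delta_j^{c_4}+\Lambda^{-7/20}
\end{equation}
for any fixed smooth unit vector $v$, as soon as $\delta_j$ is small in terms of $v$.

Let $t=\Lip(\Psi)/r$. We may assume that $t$ is small, and, on increasing it, that $t\ge\delta_0^{4d}$. Take $j$ maximal with $\delta_j^{4d}\le t$. Then
\[
\|\Psi-S_{\rho_j}^*\Psi\|_\infty\ll\delta_j^{-2d}t\le t^{1-b/2}\le t^{1/3}.
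\]
Together with (\ref{final}), this proves the theorem for $v_1=v_2$, with $c=c_4/(4d)$. The general case follows by polarisation. \qed

\section{Geometric Interpretations}
\label{geometric}

The coordinates of the microlocal lift in \cite{Ma} are the distributions $\phi_{v_1}\overline{\phi_{v_2}}$, where $v_1$ lies in a fixed $K$-type and $v_2$ is the delta distribution at the identity of $K$. Against symbols of bounded $K$-type, $v_2$ may be replaced by a fixed $K$-finite truncation. The conjectured limit is then $\langle v_1,v_2\rangle$ times Haar measure, so corollary \ref{conj} follows from theorem \ref{main}. Cusp forms are admissible choices of $\Psi$. The archimedean lower bound of \cite{Ma} therefore gives (\ref{ldecay}) with $O_{\pi'}(r^2(\log r)^{-2/3})$ on the right, for every fixed cuspidal $\pi'$ occurring in $L^2(X)$.

The first part of corollary \ref{balls} follows by duality, since the ball averages of a bounded function on $Y$ have Lipschitz constant $O(1/\rho)$. In the same way, $\|S_{M/r}|\phi_v|^2-1\|_1\ll M^{-c}+\Lambda^{-1/3}$ for a fixed unit vector $v$ and $1\le M\le r$. Lemma \ref{decouple}, with $R=M$ and $M_0=1$, then gives the second part for $M\le r^{1/12}$, and larger $M$ follow by monotonicity. Finally,
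\[
1\le M^{1/2}\|s\|_1+\int(|s|^2-M)_+,
\]
and a large fixed $M$ gives $\|s\|_1\gg1$.

It remains to see that the range in theorem \ref{main} is optimal. Let $v_1,v_2$ be fixed smooth orthonormal vectors. The matrix $\mathbf M=(\phi_{v_i}\overline{\phi_{v_j}})$ has rank at most one at every point, so it is at distance at least 1 from the identity $\mathbf 1$. As $\|Z\mathbf M\|_1\ll r$, we have $\|S_{c'/r}\mathbf M-\mathbf 1\|_1\ge1/2$ for a small constant $c'$. Some entry therefore has discrepancy $\gg1$ against a function with $|\Psi|\le1$ and $\Lip\Psi\ll r$. Multiplying $\Psi$ by a small constant shows that the discrepancy does not tend to zero uniformly on $\Lip\Psi\le\e r$, for any fixed $\e>0$.

\end{document}
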